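\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{df}{Definition}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pt}{\partial_\theta}
\newcommand{\fin}{\hfill$\blacksquare$\par\medskip}
\begin{document}

\title{On the Instantaneous Formation of the Physical Vacuum Boundary in Multi-Dimensional Motions of a Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a polytropic gas surrounded by vacuum in two or more dimensions. Initially the squared sound speed vanishes like the $a$-th power of the distance to the boundary, $0<a<2$. Jang and Masmoudi conjectured that such a boundary turns at once into a physical vacuum, for which the power is $1$. We prove this for $1<\gamma\leq3$, any smooth bounded domain, and any smooth initial velocity which is irrotational near the boundary. No symmetry, smallness or analyticity is assumed. The solution is unique among weak solutions whose energy does not exceed its initial value. It is constructed by a Nash-Moser iteration.
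\end{abstract}

\section{Introduction}

We study a finite mass of gas in $\mathbb{R}^d$, $d\geq2$, which obeys the compressible Euler equations
\begin{equation}\label{E}
\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P=-\rho\nabla V.
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$. The external potential $V\in C_0^\infty(\mathbb{R}^d)$ is given and may be zero. The units are chosen so that the pressure is $P=\frac{\gamma-1}{\gamma}\rho^\gamma$, $\gamma>1$. With $n=1/(\gamma-1)$, the enthalpy is $h=\rho^{1/n}$ and the sound speed is $c=\sqrt{h/n}$.

At $t=0$ the gas occupies a bounded domain $\Omega$ with smooth boundary $Y$. Our assumptions on the initial values $h_0,u_0$ are the following.

\medskip
\noindent(A1) {\it $h_0$ is smooth and positive in $\Omega$, and near $Y$ we have $h_0=\kappa\operatorname{dist}(\cdot,Y)^a$, where $0<a<2$ and $\kappa\in C^\infty(\overline\Omega)$ is positive.}

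\noindent(A2) {\it $u_0\in C^\infty(\overline\Omega)$, and $\operatorname{curl}u_0=0$ near $Y$.}

\noindent(A3) {\it $\nu>1$, where}
$$m:=\frac2a-1,\qquad \delta:=\frac{2}{2-a}=1+\frac1m,\qquad \nu:=m+n+\frac12 .$$

{\bf Remark} If $1<\gamma\leq3$, then (A3) holds for every $a\in(0,2)$. If $a\leq4/3$, it holds for every $\gamma>1$. A smooth density with non-zero gradient on $Y$ has $a=\gamma-1$, and is covered for $1<\gamma<3$.\hfill$\square$

\medskip
We recall what is known. When $c$ is smooth across the boundary, which requires $a\geq2$, the equations can be treated as a symmetric hyperbolic system \cite{MUK}. The pressure then does not accelerate the boundary. The case $a=1$ is the \emph{physical vacuum} of \cite{Liu}, \cite{LY}, characterized by $0<|\nabla h|<\infty$ on the boundary. It is locally well posed by \cite{CS}, \cite{JM15}, \cite{IT}. For a spherically symmetric atmosphere, Makino \cite{Makino} obtained solutions of this kind by the Nash-Moser theorem.

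The exponents $0<a<1$ and $1<a<2$ are covered by neither theory. Jang and Masmoudi conjectured that such a boundary changes instantaneously into a physical vacuum; see \cite[\S1.1]{JM15} and \cite{JM12}. The closest results that we know concern self-similar flows in one dimension. Jenssen \cite{Jenssen} found such flows whose boundary starts to move at once. Jang, Liu and Masmoudi \cite{JLM1} constructed, for $1<\gamma<3$, flows whose boundary waits, becomes H\"older singular, and then moves as a physical vacuum while emitting a weak discontinuity. For the breakdown of smooth vacuum boundaries see \cite{Serre}, \cite{JLM2}, and for multi-dimensional rarefaction waves with vacuum see \cite{JL}.

Our aim, stated roughly, is this.

\medskip
{\bf Main Goal} {\it Under (A1)--(A3) the Cauchy problem has, for a short time, exactly one solution of admissible energy. For every $t>0$ it has a smooth physical vacuum boundary, on which $|\nabla h|$ is comparable to $t^{\delta-2}$.}

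\medskip
{\bf Remark} We do not treat $\nu\leq1$, nor vorticity which reaches the boundary. In the latter case the regularity proved below cannot be expected. Add to the planar flow of Section 2 a passively transported tangential velocity with initial value $x$. By conservation of mass it behaves for $t>0$ like the power $(n+1)/(an+1)$ of the distance to the vacuum, so it is not Lipschitz if $a>1$.\hfill$\square$

\medskip
The method comes from \cite{Makino}. There the degenerate operator
$$\triangle_N=x\frac{d^2}{dx^2}+\frac N2\frac{d}{dx}$$
is regarded as the radial Laplacian of a possibly fractional dimension $N$. The essential observation is that linearization at any nearby state leaves $N$ unchanged, because the new first order terms carry a factor $x$. One can therefore estimate derivatives along the boundary by the energy method, recover normal derivatives by inverting $\triangle_N$, and leave the loss of derivatives to the Nash-Moser theory.

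We carry out this plan around a self-similar flow instead of an equilibrium, with the initial edge $\{0\}\times Y$ sent to infinity by a logarithmic time. Two new difficulties appear. First, the energy inequality allows a growth which is too fast for our error terms. We improve the decay of the errors beforehand by solving the planar linearized equation, which is exactly a radial wave equation of dimension $2n$. Second, the edge emits a sound front $\Sigma$ of unknown position, across which the flow has only finite regularity. We fix $\Sigma$ by a change of variables and use the good unknown of Alinhac \cite{Alinhac}; for sound fronts away from vacuum see also \cite{Metivier}. The resulting quadratic error is one normal derivative too rough, and we repair it by a transport equation.

Section 2 treats the planar flow. The theorems are stated in Section 3. Existence is proved in Sections 4 and 5, and uniqueness in Section 6.

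\section{Analysis of the planar problem}

Consider one-dimensional flow with $V=0$ and the data $h=x^a$, $u=0$ on $x>0$. We claim no novelty for its existence (compare \cite{Jenssen}), but we need several precise properties. We use the classical hodograph transformation \cite{CF}. Put
$$s=-u,\qquad\sigma=2nc=2\sqrt{nh},\qquad p=s+\sigma,\qquad q=s-\sigma .$$
The equations say that $q$ is constant along $dx/dt=u+c$ and $p$ along $dx/dt=u-c$. With $p,q$ as independent variables they become
\begin{equation}\label{hod}
x_p=(u+c)t_p,\qquad x_q=(u-c)t_q .
\end{equation}
The compatibility condition is
\begin{equation}\label{epd}
t_{pq}=\frac{n+\frac12}{p-q}(t_p-t_q),\qquad\mbox{that is,}\qquad
nt_{ss}=ht_{hh}+(n+1)t_h .
\end{equation}
The right-hand side is $\triangle_Nt$ in the variable $h$, with $N=2n+2$. On $s,\sigma\geq0$ we take the solution given by Poisson's formula,
\begin{equation}\label{poi}
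t=C_0\int_{-1}^1f(s+\sigma\vartheta)(1-\vartheta^2)^{n-\frac12}d\vartheta,\qquad f(r)=r|r|^{m-1},
\end{equation}
and we put, with Euler's beta function $\mathrm B$,
$$C_0=\frac{(4n)^{1-1/a}}{(2-a)\mathrm B(\frac m2,n+\frac12)},\qquad
b=\frac1\delta\Big(C_0\mathrm B(\tfrac12,n+\tfrac12)\Big)^{-1/m}.$$
From now on we fix $\alpha$ with $0<\alpha\leq1/2$ and $1+\alpha<\nu$.

\begin{Proposition}\label{P1}
The planar problem has a $C^1$ solution $(\bar h,\bar u)$ on $\mathcal K=\{t\geq0,\ x\geq-bt^\delta\}\setminus\{0\}$ with the following properties.

1) Under $(t,x)\mapsto(\ell t,\ell^\delta x)$, the functions $\bar u$ and $\bar h$ are homogeneous of degrees $\delta-1$ and $2\delta-2$. Moreover $t_p>0$ and $t_q>0$.

2) The curve $x=-bt^\delta$ is a particle path, on which $\bar h=0$ and $\bar h_x=\delta(\delta-1)bt^{\delta-2}$. Elsewhere $\bar h>0$.

3) The solution is smooth on $\mathcal K$ off the characteristic $q=0$, which has the form $x=(\theta_*-b)t^\delta$ with $\theta_*>0$. At $t=1$, for small $z=x+b-\theta_*$, each of $\bar h,\bar u$ is an affine function of $z$ plus $|z|^{1+\alpha}f_*(z)$, where all $(z\partial_z)^if_*$ are bounded.
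\end{Proposition}

{\bf Proof} For $q>0$ the function (\ref{poi}) is smooth and even in $\sigma$, hence smooth in $(s,h)$. For $q<0$ it is smooth as well: split $f$ by a cut-off near $r=0$, and use $r$ as the variable of integration in the singular piece. It solves (\ref{epd}), by approximation of $f$ with smooth functions. We have
$$t_p,\ t_q=\frac{C_0m}{2}\int_{-1}^1|s+\sigma\vartheta|^{m-1}(1\pm\vartheta)(1-\vartheta^2)^{n-\frac12}d\vartheta>0 .$$
The two singular factors meet only as $q\to0$, and the sum of their exponents is $\nu-2>-1$. So the integrands are uniformly integrable, and $t$ is $C^1$ away from the origin.

By homogeneity, $g(q)=t(1,q)$ satisfies
$$(1-q)\big((m-1)g'-qg''\big)=(n+\tfrac12)\big(mg-(1+q)g'\big).$$
The point $q=0$ is regular singular with exponents $0$ and $\nu$. On either side of it, $g$ is an analytic function plus $|q|^\nu(g_1+g_2\log|q|)$ with analytic $g_1,g_2$. Since $g\in C^1$, it has the form described in 3), with $q$ in place of $z$.

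Let $x$ be the solution of (\ref{hod}) which is homogeneous of degree $m+1$. Then
$$x_s=-st_s+\frac hnt_h,\qquad x_h=t_s-st_h,\qquad t_sx_h-t_hx_s=4t_pt_q>0 .$$
On $s=0$ we have $t=0$ and, by the choice of $C_0$, $x=h^{1/a}$. On $h=0$ we have $dx/dt=u$ and $x=-bt^\delta$. The map $(s,h)\mapsto(t,x)$ commutes with the dilations and has positive Jacobian. It therefore induces a strictly monotone map between the intervals of orbits, and is a $C^1$ diffeomorphism onto $\mathcal K$. Its inverse is the solution. The value of $\bar h_x$ in 2) is minus the acceleration of the boundary. Finally, the form in 3) is preserved by smooth operations and by inversion of a function with non-zero derivative.\fin

The next bound will be used for uniqueness.

\begin{Proposition}\label{P2}
We have $t\bar u_x\geq-n/m$.
\end{Proposition}

{\bf Proof} From $\bar u_x=t_h/(4t_pt_q)$ and $mt=pt_p+qt_q$ we get
$$t\bar u_x+\frac nm=\frac nm\cdot\frac{pt_p^2-qt_q^2}{(p-q)t_pt_q}.$$
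This is positive if $q\leq0$. For $0<q<p$ put $I=\sqrt p\,t_p-\sqrt q\,t_q$. By (\ref{epd}) and $pt_{pq}+qt_{qq}=(m-1)t_q$,
$$\sqrt q\,I_q=\frac{n+\frac12}{\sqrt p-\sqrt q}\,I-(m+n)t_q .$$
If $I\leq0$ at some point, then $I$ decreases strictly in $q$ from there on. This contradicts $I=0$ at $q=p$.\fin

Let $\bar\varphi$ be the potential: $\bar\varphi_x=\bar u$, $\bar\varphi_t=-\bar h-\bar u^2/2$, $\bar\varphi|_{t=0}=0$. It is homogeneous of degree $2\delta-1$. Regard $n(\partial_t+u\partial_x)h+hu_x=0$ as an equation for the potential and linearize it at $\bar\varphi$. The resulting operator has the principal part $-n(t_pt_q)^{-1}\partial_p\partial_q$. By translation invariance it annihilates $1$, $s$ and $h+s^2/2$, which determines its lower order terms. Off $q=0$ it is therefore
\begin{equation}\label{box}
-\frac{n}{t_pt_q}\Big(\partial_p\partial_q-\frac{n-\frac12}{p-q}(\partial_p-\partial_q)\Big)
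=-\frac{n}{4t_pt_q}\Big(\partial_s^2-\partial_\sigma^2-\frac{2n-1}{\sigma}\partial_\sigma\Big).
\end{equation}

We need similarity coordinates which reach the initial line. Choose a smooth $\ell_1\geq0$ on $\mathcal K$, homogeneous of degree $1$, positive on $t=0$, and zero for $x\leq(\theta_*+1-b)t^\delta$. For small $\epsilon_0>0$ the function $\ell=t+\epsilon_0\ell_1$ satisfies
\begin{equation}\label{timelike}
\ell_p>0,\qquad \ell_q>0 .
\end{equation}
Parametrize the arc $\ell=1$ by arc length as $(\mathsf t(\theta),\mathsf x(\theta))$, $0\leq\theta\leq\Theta$, starting from the vacuum. Then $\mathsf t=1$ and $\mathsf x=\theta-b$ for $\theta\leq\theta_*+1$, and $\mathsf t(\Theta)=0$. We put $\bar\Psi(\theta)=\bar\varphi(\mathsf t(\theta),\mathsf x(\theta))$.

\section{Statement of the main result}

Extend $\kappa$ smoothly across $Y$. Extend $u_0$ to a field in $C_0^\infty(\mathbb{R}^d)$ which is irrotational near $Y$. This is possible because, in a collar, a closed 1-form is the pull-back of its restriction to $Y$ plus an exact form. Let $\Xi_t$ be the free fall,
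$$\partial_t^2\Xi_t=-\nabla V(\Xi_t),\qquad\Xi_0=\mathrm{id},\qquad\partial_t\Xi_t|_{t=0}=u_0,$$
and let $\mathbf n$ be the outer unit normal of $Y$.

\begin{Theorem}\label{T1}
Assume (A1)--(A3). There are $T>0$, bounded domains $\Omega(t)$ with $\Omega(0)=\Omega$, and a solution of (\ref{E}) on $[0,T]$ with the given data, such that:

1) $h>0$ in $\Omega(t)$ and $h=0$ elsewhere. The functions $h,u$ are continuous on $\mathcal G=\bigcup_t\{t\}\times\overline{\Omega(t)}$ and $C^1$ on $\mathcal G\setminus(\{0\}\times Y)$. On the latter set they are $C^\infty$ up to the boundary, except possibly on a smooth characteristic hypersurface whose distance from $\partial\Omega(t)$ is comparable to $t^\delta$.

2) $\partial\Omega(t)$ moves with the gas. It consists of the points $\Xi_t(y+\varrho(t,y)\mathbf n(y))$, $y\in Y$, where $\varrho$ is smooth for $t>0$. At these points $0<|\nabla h|<\infty$ for $0<t\leq T$, and
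$$\varrho=b\kappa(y)^{\delta/2}t^\delta(1+O(t)),\qquad
|\nabla h|=\delta(\delta-1)b\kappa(y)^{\delta/2}t^{\delta-2}(1+O(t)).$$
\end{Theorem}

\begin{Theorem}\label{T2}
The time $T$ can be chosen so that the following holds. Let $(\rho^*,u^*)$ solve the same Cauchy problem in the sense of distributions on $[0,T')\times\mathbb{R}^d$, $T'\leq T$, with $0\leq\rho^*\in L^\infty(0,T';L^1)$. Suppose that the energy
$$\mathcal H(t)=\int\Big(\frac12\rho^*|u^*|^2+nP(\rho^*)+\rho^*V\Big)$$
is at most the energy $\mathcal H_0$ of the data for almost all $t$. Then $(\rho^*,\rho^*u^*)=(\rho,\rho u)$ almost everywhere.
\end{Theorem}

In the rest of this section we turn the problem near $\{0\}\times Y$ into an equation $F(w)=0$ on a fixed domain, and examine its linearization.

Let $\mu=\kappa^\delta|_Y$. Near $Y$ we use coordinates $(x,y)$, where $y$ is the nearest point of $Y$ and $x$ is $(\kappa/\mu(y))^{1/a}$ times the signed distance, positive in $\Omega$. Then $h_0=\mu x^a$, and $\mu|\nabla x|^2=1$ on $Y$. We carry these coordinates along by $\Xi_t$, and from now on $\partial_t$ is taken at fixed $(x,y)$. The Euclidean metric becomes a smooth metric $g(t)$.

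The velocity $u^b$ of the free fall stays irrotational near $\Xi_t(Y)$. Hence $u=u^b+\nabla\varphi$ and $h=-\partial_t\varphi-\frac12|\nabla\varphi|^2$ solve (\ref{E}) where $h>0$, provided that
\begin{equation}\label{pot}
\mathcal P[\varphi]:=nDh+h\big(\Delta\varphi+\partial_t\log\sqrt{\det g}\big)=0,\qquad D=\partial_t+\nabla\varphi\cdot\nabla .
\end{equation}
The data are $\varphi=0$, $\partial_t\varphi=-\mu x^a$. The linearized operator is
\begin{equation}\label{lin}
\mathcal P'[\varphi]=-nD^2+h\Delta+n\nabla h\cdot\nabla-\big(\Delta\varphi+\partial_t\log\sqrt{\det g}\big)D .
\end{equation}

Our fixed domain is $\{(\tau,\theta,y)\}=(-\infty,0]\times[0,\Theta]\times Y$. Put $z=\theta-\theta_*$ and $\Sigma=\{z=0\}$. Let $Y_1,\dots,Y_d$ be the projections of the Cartesian coordinate fields onto $Y$, and let $Z^I$ denote a product of $|I|$ fields among $\partial_\tau,Y_1,\dots,Y_d$.

Let $\mathcal A$ be the space of functions which are smooth off $\Sigma$ and for which all the norms
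$$|f|_k=\max_{|I|+2i\leq k}\sup|Z^I(z\pt)^if|$$
are finite. Let $\mathcal S$ be the subspace of functions independent of $\theta$. For $l=-1,0,1,2$ we put
$$\CC^l=\Big\{f=\sum_{0\leq i\leq l}z^if_i+|z|^{l+\alpha}f_*\ \Big|\ f_i\in\mathcal S,\ f_*\in\mathcal A\Big\},$$
with the sum of the norms of the components. The norm of $f\in e^{j\tau}\CC^l$ is that of $e^{-j\tau}f$. We write $|\cdot|_k$ in each of these spaces. Their elements are smooth up to $\theta=0$ and $\theta=\Theta$. The calculus in them is collected in Appendix A. Proposition \ref{P1} says that $\bar\Psi\in\CC^2$.

The unknown is an element of
$$\mathfrak E=\{w=(\Phi,\xi_0,\xi_*)\in e^\tau(\CC^2\times\mathcal S\times\mathcal S)\ |\ \Phi=\Phi_\theta=0\mbox{ on }\theta=\Theta\}.$$
Take cut-off functions $\chi_0(\theta),\chi_*(\theta)$ with disjoint supports in $[0,\theta_*+1)$, equal to $1$ near $0$ and near $\theta_*$ respectively. With a small parameter $\lambda>0$ we put
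$$\ell=\lambda e^\tau,\qquad\varpi=\ell^\delta,\qquad\xi=\chi_0\xi_0+\chi_*\xi_*,\qquad\Psi=\bar\Psi+\Phi,$$
\begin{equation}\label{ans}
t=\ell\,\mathsf t(\theta),\qquad x=\ell^\delta(\mathsf x(\theta)+\xi),\qquad\varphi=\mu\ell^{2\delta-1}\Psi .
\end{equation}
For small $w$ this defines a $C^2$ function $\varphi(t,x,y)$ with the required data.

\begin{df}
We always assume $|w|_r\leq\epsilon$ and $\lambda\leq\epsilon$, where $\epsilon$ is small. The even integer $r$ will be enlarged finitely many times. It does not depend on $k$, and constants do not depend on $w$ or $\lambda$. We call $A$ {\bf tame}, and we say that $\psi$ is {\bf controlled} by $f$, if respectively, for all $k$,
$$|A|_k\leq C_k(1+|w|_{k+r}),\qquad|\psi|_k\leq C_k(|f|_{k+r}+|w|_{k+r}|f|_r).$$
\end{df}

By interpolation, for even $k$ and $k_0+\dots+k_l\leq k$,
\begin{equation}\label{multi}
(1+|w|_{k_1+r})\cdots(1+|w|_{k_l+r})|f|_{k_0+r}\leq C_{k,l}(|f|_{k+r}+|w|_{k+r}|f|_r).
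\end{equation}
So control is transitive, survives multiplication by tame coefficients, and survives any induction by Leibniz' rule in which the total order does not increase.

We introduce the normalized quantities
$$H=\frac{\ell^{2-2\delta}h}{\mu},\qquad\Pi=\frac{\ell^{3-2\delta}\mathcal P[\varphi]}{\mu},\qquad
L\psi=\frac{\ell^{3-2\delta}}{\mu}\mathcal P'[\varphi](\mu\ell^{2\delta-1}\psi),$$
$$\mathsf g(df,df')=\ell^2(h\nabla f\cdot\nabla f'-nDf\,Df'),\qquad\Gamma=\mathsf g(d\theta,d\theta).$$
Here $\mathsf g$ is the principal form of $L$. Consider the fields $\ell\partial_t,\ell^\delta\partial_x,\ell^\delta Y_j$ of the coordinates $(t,x,y)$. They are combinations of
$$\partial_\tau,\qquad E_0:=\pt,\qquad E_j:=\varpi Y_j\quad(1\leq j\leq d),$$
and conversely, with coefficients smooth in $\theta,\varpi,\xi,\partial\xi$. So all the normalized quantities are smooth functions of $\theta,y,\ell,\varpi$ and the derivatives of $\Psi,\xi$. Setting $\ell=\varpi=0$ and $w=0$ in them gives their \emph{planar values}, which belong to the flow of Section 2.

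The functions $H,\Gamma$ contain only first derivatives and lie in $\CC^1$. The function $\Pi-\Gamma\Psi_{\theta\theta}$ does not contain $\Psi_{\theta\theta}$ and also lies in $\CC^1$. We define $F=(F_0,F_1,F_2)$ by
\begin{equation}\label{F}
F_0=\Pi-\chi_*F_2\Psi_{\theta\theta},\qquad F_1=H|_{\theta=0},\qquad F_2=\Gamma|_\Sigma .
\end{equation}
Since $(\Gamma-\chi_*F_2)\Psi_{\theta\theta}\in z\CC^0\subset\CC^1$, we have $F_0\in\CC^1$. The planar value of $F$ is zero, and $\ell,\varpi$ have size $O(\lambda)$ in $e^\tau\mathcal S$. By Taylor's formula, $F(w)$ is tame in $e^\tau(\CC^1\times\mathcal S\times\mathcal S)$, and
\begin{equation}\label{tay}
\begin{split}
&|F(0)|_0\leq C\lambda,\qquad|F'(w)v|_0\leq C|v|_r,\\
&|F(w+v)-F(w)-F'(w)v|_0\leq C|v|_r^2 .
\end{split}
\end{equation}

If $F(w)\neq0$, the surfaces $\theta=0$ and $\Sigma$ need not be characteristic for $L$, so we modify $L$. On $\theta=0$, (\ref{pot}) shows that $F_0$ is $n(\ell D\theta)H_\theta$ plus a tame combination of $Z^IF_1$, $|I|\leq1$. As $H_\theta\geq1/C$ there, $\ell D\theta|_{\theta=0}$ is controlled by $F(w)$. Let $\tilde L$ be obtained from $L$ by replacing $h$ and $D$ in (\ref{lin}) with
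$$\tilde h=h-\chi_0h|_{\theta=0},\qquad\tilde D=D-\chi_0(D\theta)|_{\theta=0}\,\pt,$$
and then subtracting $\chi_*F_2\pt^2$. Thus
\begin{equation}\label{mod}
L=\tilde L+\chi_*F_2\pt^2+L',
\end{equation}
where the coefficients of $L'$ are supported in $\operatorname{supp}\chi_0$ and controlled by $F(w)$.

\begin{Lemma}\label{L1}
The operator $\tilde L$ has the following three forms. Repeated indices are summed.

1) With $\DD=\DD_0+\theta\beta^0\pt$ and $\DD_0=\partial_\tau+\sum_{j\geq1}\beta^jE_j$,
\begin{equation}\label{form1}
\tilde L=-e_1\big\{\DD^2-\theta^{1-n}E_i\theta^nG^{ij}E_j+B\DD+\theta B^iE_i+B'\big\}.
\end{equation}
Here $G$ is symmetric, $G^{ij}E_i\psi E_j\psi\geq\sum|E_i\psi|^2/C$, and on $\theta=\Theta$ we have $\beta^0<0$ and $G^{00}<\theta(\beta^0)^2$.

2) $\tilde L=e_2\hat L$, where $\hat L=z(\theta\pt^2+n\pt)+\mathcal R$ and
\begin{equation}\label{form2}
\mathcal R=A\DD_0^2+\theta\sum_{|I|\leq1}A_IZ^I\pt+\theta\varpi^2A^{ij}Y_iY_j+\sum_{|I|\leq1}A'_IZ^I .
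\end{equation}

3) On a fixed strip $|z|\leq z_0$, in which $\chi_*=1$,
\begin{equation}\label{form3}
\tilde L=e_3(\TT\pt+\mathcal N),\qquad\TT=\partial_\tau+\varpi\mathsf b^jY_j-\mathsf az\pt+\mathsf c .
\end{equation}
Here $\mathcal N$ is a combination of $Z^I$, $|I|\leq2$, and $\mathsf a\geq1/(2m)$, $\mathsf c\geq(1+\alpha)\mathsf a$.

The coefficients $e_1,e_3,\beta^i,G^{ij},\mathsf b^j$ are tame in $\CC^1$, the others are tame in $\CC^0$, and $|e_i|\geq1/C$. Each coefficient differs from its planar value by a function which is tame in $e^\tau\CC^0$. The planar operators contain no $Y_j$, and their coefficients depend only on $\theta$.
\end{Lemma}

{\bf Proof} The regularity and decay of the coefficients follow from the formulas below by Appendix A. The coefficients are uniformly $O(\epsilon)$-close to their planar values, so strict inequalities need only be checked for these.

1) By (\ref{timelike}), $e_1=-\mathsf g(d\tau,d\tau)>0$. We complete the square in $\partial_\tau$. Away from $\theta=0$ the principal form is uniformly Lorentzian in the frame $\partial_\tau,E_i$, so $G$ is positive. Near $\theta=0$ we have $e_1=n$, and $\DD=\ell\tilde D$ is tangent to $\theta=0$. There $\tilde h=\theta h_1$ with $h_1>0$, and
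$$\tilde h\Delta+n\nabla\tilde h\cdot\nabla=\theta^{1-n}\dv(\theta^nh_1\nabla\,\cdot\,)+(n-1)\theta\nabla h_1\cdot\nabla .$$
Conjugation by $\mu\ell^{2\delta-1}$ changes only $B,B^i,B'$. The inequalities on $\theta=\Theta$ say that $t=0$ is spacelike and that $\DD$ points to the future.

2) The coefficient of $\pt^2$ in $\tilde L$ is $\tilde\Gamma=e_1\theta(G^{00}-\theta(\beta^0)^2)\in\CC^1$. It vanishes on $\Sigma$, so $\tilde\Gamma=\theta ze_2$ with $e_2\in\CC^0$. In the planar case $\theta$ is a function of $q/p$, and
$$\Gamma=-n\ell^2\frac{\theta_p\theta_q}{t_pt_q}=n\ell^2\frac{q\theta_q^2}{pt_pt_q}\qquad(\theta>0),$$
while $\Gamma=\theta H_\theta+O(\theta^2)$ at $\theta=0$. Hence $e_2$ does not vanish. By (\ref{form1}), the coefficient of $\pt$ is $ne_1G^{00}+O(\theta)=nze_2+O(\theta)$. Expanding (\ref{form1}) gives (\ref{form2}).

3) Put $e_3=2\mathsf g(d\tau,d\theta)$ and $\mathsf a=-\tilde\Gamma/(ze_3)$. The planar $e_3$ is not zero on $\Sigma$, since $d\tau$ is timelike and $d\theta$ is null. In the planar case, as $q\to0$,
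$$p\tau_p\to m,\qquad p\theta_p/z\to-1,\qquad p\theta_{pq}/\theta_q\to-1 .$$
In this limit the terms of (\ref{box}) which contain $\pt$ are a multiple of $(m\partial_\tau-z\pt+n-\frac32)\pt$. Conjugation by $\ell^{2\delta-1}$ adds $m(2\delta-1)=m+2$ to the constant. So the planar values on $\Sigma$ are $\mathsf a=1/m$ and $\mathsf c=\nu/m$. Since $\nu>1+\alpha$, a small $z_0$ will do.\fin

{\bf Remark} Part 2) is the counterpart of \cite[Lemma 2]{Makino}. The operator $\theta\pt^2+n\pt=\triangle_{2n}$ is the same for all $w,\tau,y$, and every other $\pt$ carries a factor $\theta$.\hfill$\square$

\medskip
Let $\hat L_0$ be the planar value of $\hat L$. It is a special case of Lemma \ref{L1}, with $E_j=0$ for $j\geq1$. Let $\|\cdot\|$ be the norm of $L^2(\theta^{n-1}d\theta dy)$ at fixed $\tau$, and put
$$\EE[\psi](\tau)=\|\psi\|+\|\DD\psi\|+\sum_i\|\theta^{1/2}E_i\psi\| .$$

\begin{Lemma}\label{L2}
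There is a constant $K\geq0$ with the following property. Let $\psi$ be $C^1$ everywhere and $C^2$ off $\Sigma$, with $\hat L\psi$ bounded. Suppose that $\psi=\psi_\theta=0$ on $\theta=\Theta$ and $\EE[\psi]=o(e^{K\tau})$ as $\tau\to-\infty$. Then
$$\EE[\psi](\tau)\leq C\int_{-\infty}^\tau e^{K(\tau-\tau')}\|\hat L\psi(\tau')\|d\tau' .$$
For $\hat L_0$ one can take $K=0$.
\end{Lemma}

{\bf Proof} Apply the operator in braces in (\ref{form1}) to $\psi$, multiply by $\theta^{n-1}\DD\psi$, and integrate on each side of $\Sigma$. The flux contains only first derivatives, so the contributions of $\Sigma$ cancel. It vanishes on $\theta=\Theta$ and is $O(\theta^n)$ at $\theta=0$. We have $\DD\theta=O(\theta)$, and $[\DD,E_i]$ is a bounded combination of the $E_j$. Hence
$$\frac{d}{d\tau}\int\big(\psi^2+(\DD\psi)^2+\theta G^{ij}E_i\psi E_j\psi\big)\theta^{n-1}d\theta dy\leq C\EE^2+C\EE\|\hat L\psi\|,$$
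and Gronwall's lemma gives the first assertion.

For $\hat L_0$ we use (\ref{box}) for $\psi^\flat=e^{(2\delta-1)\tau}\psi$, with $\ell=e^\tau$ and the multiplier $\sigma^{2n-1}\psi_s^\flat$. This energy identity has no bulk error. Again $\Sigma$, $s=0$ and $\sigma=0$ contribute nothing. Let $Q(\tau)^2$ be the flux through a level set of $\tau$, integrated in $y$. Its density is proportional to $(\tau_q(\psi_p^\flat)^2+\tau_p(\psi_q^\flat)^2)\sigma^{2n-1}$, and
$$\partial_p=t_p(\partial_t+(u+c)\partial_x),\qquad\partial_q=t_q(\partial_t+(u-c)\partial_x).$$
Use (\ref{timelike}), homogeneity, and Hardy's inequality $\|\psi\|\leq\frac2n\|\theta\psi_\theta\|$. They show that $Q$ is comparable to $e^{\omega\tau}\EE$, where $\omega=(m+n+1)/m>0$, and that $dQ^2/d\tau\leq Ce^{\omega\tau}Q\|\hat L_0\psi\|$. So the inequality holds even with the kernel $e^{-\omega(\tau-\tau')}$.\fin

\section{Proof of the main result}

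We need two facts on linear equations, which are proved in Section 5. Differential equations are understood to hold off $\Sigma$, unless they are posed on $\Sigma$.

\begin{Lemma}\label{L3}
Let $j\geq1$.

1) Let $\mathsf c'$ be one of $\mathsf a,\mathsf c,\mathsf c-\mathsf a$. For $f\in e^{j\tau}\mathcal S$, the equation $(\partial_\tau+\varpi\mathsf b^iY_i+\mathsf c')\eta=f$ on $\Sigma$ has a solution $\eta\in e^{j\tau}\mathcal S$ controlled by $f$.

2) Let $\TT'$ be $\TT$ or $\TT-\mathsf a$. Given $f\in e^{j\tau}\CC^0$ and data in $e^{j\tau}\mathcal S$ on $z=\pm z_0$, the equation $\TT'\eta=f$ has a unique solution on $0<|z|\leq z_0$. It belongs to $e^{j\tau}\CC^0$ and is controlled by $f$ and the data. If $f|_\Sigma=0$, then $\eta|_\Sigma=0$.
\end{Lemma}

\begin{Lemma}\label{L4}
For $f\in e^\tau\CC^0$ there is $\psi\in e^\tau\CC^1$, controlled by $f$, such that $\tilde L\psi=f$, and $\psi=\psi_\theta=0$ on $\theta=\Theta$.
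\end{Lemma}

From these we obtain Newton's correction up to a quadratic error.

\begin{Proposition}\label{P3}
There is $\dot w\in\mathfrak E$, controlled by $F(w)$, such that
$$|F(w)+F'(w)\dot w|_0\leq C|F(w)|_r^2 .$$
\end{Proposition}

{\bf Proof} Dots denote variations in the direction $\dot w=(\dot\Phi,\dot\xi_0,\dot\xi_*)$. Put
$$\zeta=\dot\xi/(1+\xi_\theta),\qquad\psi=\dot\Phi-\zeta\Psi_\theta .$$
At a fixed point $(t,x,y)$, the function $\tau$ does not vary, $\theta$ varies by $-\zeta$, and $\varphi$ varies by $\mu\ell^{2\delta-1}\psi$. Therefore
$$\dot\Pi=L\psi+\zeta\Pi_\theta,\quad\dot H=M_1\psi+\zeta H_\theta,\quad
\dot\Gamma=M_2\psi+\zeta\Gamma_\theta-2\mathsf g(d\theta,d\zeta),$$
where $M_1,M_2$ are first order operators with tame coefficients in $\CC^1$. On $|z|\leq z_0$ we have $\zeta=\dot\xi_*$, and $\Gamma_\theta=-e_3\mathsf a$ on $\Sigma$. Hence
\begin{equation}\label{dF}
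\begin{split}
\dot F_0&=L\psi+\zeta\Pi_\theta-\chi_*\dot F_2\Psi_{\theta\theta}-\chi_*F_2\dot\Phi_{\theta\theta},\\
\dot F_1&=(M_1\psi+H_\theta\dot\xi_0)|_{\theta=0},\\
\dot F_2&=\big(M_2\psi-e_3(\partial_\tau+\varpi\mathsf b^jY_j+\mathsf a)\dot\xi_*\big)|_\Sigma .
\end{split}
\end{equation}
These linear expressions make sense also for $\dot\Phi\in e^\tau\CC^1$. We first work in this larger class.

{\it Step 1.} Since $\Pi=F_0+\chi_*F_2\Psi_{\theta\theta}\in e^\tau\CC^0$, Lemma \ref{L4} gives $\psi$ with $\tilde L\psi=-\Pi$. Determine $\dot\xi_0$ from $\dot F_1=-F_1$ by division, and $\dot\xi_*$ from $\dot F_2=-F_2$ by Lemma \ref{L3}, 1). All three are controlled by $F(w)$. With $\dot\Phi=\psi+\zeta\Psi_\theta$, (\ref{mod}) and (\ref{dF}) give $F_0+\dot F_0=Q$, where
$$Q=L'\psi+\zeta\pt F_0+F_2\big(\zeta(\chi_*\Psi_{\theta\theta})_\theta-\chi_*(\zeta\Psi_\theta)_{\theta\theta}\big).$$
The last term vanishes on $|z|\leq z_0$, so $Q\in e^\tau\CC^0$. Each term has two factors controlled by $F(w)$. Thus $Q$ is controlled by $F(w)$, and any fixed norm of it is $O(|F(w)|_r^2)$ once $r$ is large. However, $\zeta\pt F_0$ need not belong to $\CC^1$.

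{\it Step 2.} By Lemma \ref{L3}, 2), solve $e_3\TT\eta=Q|_\Sigma-Q$ with zero data. Then $\eta|_\Sigma=0$. Put
$$\psi_1=\chi(z)\int_0^z\eta\,dz\in e^\tau|z|^{1+\alpha}\mathcal A,$$
where $\chi$ is supported in $|z|<z_0$ and equals $1$ near $0$. Add $\psi_1$ to $\dot\Phi$. This leaves $\dot F_1,\dot F_2$ unchanged and replaces $Q$ by $Q'=Q+\tilde L\psi_1$. Near $\Sigma$ we have $Q'=Q|_\Sigma+e_3\mathcal N\psi_1$. Hence $Q'\in e^\tau\CC^1$, it is controlled by $F(w)$, and
$$F(w)+F'(w)\dot w=(Q',0,0),\qquad|Q'|_0\leq C|F(w)|_r^2 .$$

{\it Step 3.} It remains to show that the corrected $\dot\Phi$ lies in $e^\tau\CC^2$. Write $\dot\Phi=\phi_0+z\phi_1+\phi_*$ with $\phi_0,\phi_1\in e^\tau\mathcal S$ and $\phi_*\in e^\tau|z|^{1+\alpha}\mathcal A$. On $|z|\leq z_0$,
$$\tilde L\phi_*=Q'-F_0-F_0'(w)(\phi_0+z\phi_1,\dot\xi_0,\dot\xi_*)\in e^\tau\CC^1,$$
because $\phi_0+z\phi_1\in e^\tau\CC^2$. Also $\mathcal N\phi_*\in e^\tau|z|^{1+\alpha}\mathcal A\subset e^\tau\CC^1$. So $f=\TT\pt\phi_*$ belongs to $e^\tau\CC^1$. It is $O(|z|^\alpha)$, hence vanishes on $\Sigma$, and $f/z\in e^\tau\CC^0$. Now
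$$(\TT-\mathsf a)(z^{-1}\pt\phi_*)=f/z .$$
By Lemma \ref{L3}, 2), $z^{-1}\pt\phi_*\in e^\tau\CC^0$. Thus $\dot\Phi\in e^\tau\CC^2$, and every step has preserved control by $F(w)$. Near $\theta=\Theta$ we have $\dot\Phi=\psi$, so $\dot w\in\mathfrak E$.\fin

That a quadratic error is harmless in the Nash-Moser method is known from \cite{Zehnder}, \cite{Hamilton}. We need uniformity in $\lambda$, so we give the iteration, in the short form of \cite{SR}. Appendix A provides linear operators $S_R:\mathfrak E\to\mathfrak E$, $R\geq1$, such that
\begin{equation}\label{smooth}
|S_Rv|_k\leq C_kR^{k-l+r}|v|_l,\qquad|v-S_Rv|_l\leq C_kR^{l-k+r}|v|_k\qquad(l\leq k).
\end{equation}
We now fix $r$ and $\epsilon$ so that (\ref{tay}), (\ref{smooth}) and Proposition \ref{P3} hold, together with
$$|F(w)|_k+|\dot w|_k\leq C_k(1+|w|_{k+r}),\qquad|\dot w|_0\leq C|F(w)|_r .$$

\begin{Proposition}\label{P4}
If $\lambda$ is small, there is $w\in\mathfrak E$ with $|w|_r\leq\epsilon$ and $F(w)=0$.
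\end{Proposition}

{\bf Proof} Put $w_0=0$ and $w_{i+1}=w_i+v_i$, where $v_i=S_{R_i}\dot w_i$, $R_{i+1}=R_i^{3/2}$, $R_0\geq2$. The constants below are independent of $i,R_0,\lambda$. We prove by induction that
\begin{equation}\label{ind}
|w_i|_r\leq\epsilon,\qquad|F(w_i)|_0\leq R_i^{-20r}.
\end{equation}
As long as this holds, $1+|w_{i+1}|_k\leq C_kR_i^{2r}(1+|w_i|_k)$ for $k\geq r$. Since $R_0\cdots R_{i-1}\leq R_i^2$, we get $1+|w_i|_k\leq C_k^iR_i^{4r}\leq C_k'R_i^{5r}$. Hence
$$|F(w_i)|_k+|\dot w_i|_k+|v_i|_k\leq C_kR_i^{6r}$$
for every $k$, with an exponent independent of $k$.

Interpolation between this and (\ref{ind}), with $k$ large, gives $|F(w_i)|_r\leq CR_i^{-18r}$. Thus $|v_i|_0\leq CR_i^{-17r}$, and by interpolation again
\begin{equation}\label{inc}
|v_i|_l\leq C_lR_i^{-16r}\qquad\mbox{for every }l .
\end{equation}
So $|w_{i+1}|_r\leq\epsilon$ if $R_0$ is large. By (\ref{smooth}) with $k$ large, $|\dot w_i-v_i|_r\leq CR_i^{-32r}$. Proposition \ref{P3} and (\ref{tay}) now give
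$$|F(w_{i+1})|_0\leq CR_i^{-32r}\leq R_{i+1}^{-20r}$$
if $R_0$ is large. Having fixed $R_0$, we take $\lambda$ so small that (\ref{ind}) holds for $i=0$. By (\ref{inc}), $w_i$ converges in every norm.\fin

{\bf Proof of Theorem \ref{T1}} If $F(w)=0$, then $\Pi=0$. So (\ref{ans}) is a $C^2$ solution of (\ref{pot}) on $0<\ell\leq\lambda$, smooth off $\Sigma$, and $\Sigma$ is characteristic. On $\theta=0$ we have $H=0$, and also $D\theta=0$, because this quantity is controlled by $F(w)$. Since $H$ is $C^1$-close to its planar value, $H>0$ for $\theta>0$ and $H_\theta>0$ on $\theta=0$.

On $\theta=0$ we have $x=t^\delta(-b+O(t))$ and $H_\theta=\delta(\delta-1)b+O(t)$. Together with $\mu|\nabla x|^2=1+O(t)$, this gives 2). Continuity at $\{0\}\times Y$ follows from $h=O(\ell^{2\delta-2})$ and $\nabla\varphi=O(\ell^{\delta-1})$.

For small $x_1$ and $T$ the solution is thus defined for $x\leq4x_1$, $t\leq T$, and it is smooth for $x\geq x_1$. Keep the data on the part of $\Omega$ outside the layer $x<x_1$, and extend them to $\mathbb{R}^d$ smoothly, with positive density, constant at infinity. The theory of symmetric hyperbolic systems \cite[Chapter 2]{Majda} gives a smooth local solution for these data. By finite speed of propagation, the two solutions agree on $2x_1\leq x\leq3x_1$ if $T$ is small. We glue them there.\fin

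\section{Tame estimates for the linear equations}

\subsection{Proof of Lemma \ref{L3}}

Let $\TT''$ be $\TT$ with $\mathsf c$ replaced by a combination $\mathsf c''\geq0$ of $\mathsf c$ and $\mathsf a$ with constant coefficients. We first solve $\TT''\eta=f$ in $e^{j\tau}\mathcal A$. Along the characteristics, $dz/d\tau=-\mathsf az$. So every backward characteristic with $z\neq0$ reaches $|z|=z_0$ in finite time, and the solution exists and is unique. Since $\mathsf c''\geq0$,
$$\sup|\eta(\tau,\cdot)|\leq\sup_{\tau'\leq\tau,\ |z|=z_0}|\eta|+\int_{-\infty}^\tau\sup|f(\tau',\cdot)|\,d\tau' .$$

Apply this to $Z^I\eta$. By Lemma \ref{L1}, every coefficient of $[Z^I,\TT'']$ has a factor $e^\tau$. In the commutator we eliminate $z\pt$ by
\begin{equation}\label{elim}
z\pt\eta=\mathsf a^{-1}\big((\partial_\tau+\varpi\mathsf b^iY_i+\mathsf c'')\eta-f\big).
\end{equation}
Then only $Z^{I'}\eta$ with $|I'|\leq|I|$ occur, and those of top order have coefficients bounded by $C_Ie^\tau$. As $e^\tau$ is integrable, Gronwall's lemma, induction on $|I|$ and (\ref{multi}) show that $e^{-j\tau}Z^I\eta$ is controlled. To be sure that the suprema are finite, one works on $z_1\leq|z|\leq z_0$ and lets $z_1\to0$. The derivatives containing $z\pt$ follow from (\ref{elim}).

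The same argument works on $\Sigma$: cut $f$ off for large $-\tau$, solve with zero past, and pass to the limit. This proves 1).

For 2), let $\eta_0\in e^{j\tau}\mathcal S$ be the solution, given by 1), of the restriction of $\TT'\eta_0=f$ to $\Sigma$. Then $\eta_*=|z|^{-\alpha}(\eta-\eta_0)$ satisfies
$$(\TT'-\alpha\mathsf a)\eta_*=|z|^{-\alpha}(f-\TT'\eta_0)\in e^{j\tau}\mathcal A .$$
The coefficient of order zero is at least $\mathsf c-(1+\alpha)\mathsf a\geq0$. So $\eta_*$ is controlled in $e^{j\tau}\mathcal A$. If $f|_\Sigma=0$, then $\eta_0=0$.\fin

\subsection{Tangential derivatives}

In this subsection and the next, $f\in e^{j\tau}\CC^0$ with $j\geq1$, and $\psi$ solves
\begin{equation}\label{BP}
\hat L\psi=f,\qquad\theta^n\psi_\theta|_{\theta=0}=0,\qquad\psi|_{\theta=\Theta}=\psi_\theta|_{\theta=\Theta}=0,
\end{equation}
with $\psi_\theta\in L^2$ across $\Sigma$ in the sense of distributions. We put
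$$\EE_k=\sum_{|I|\leq k}\EE[Z^I\psi],\qquad N_k(\tau)=\sup_{\tau'\leq\tau}e^{-j\tau'}\EE_k(\tau').$$

\begin{Proposition}\label{P5}
Let $j\geq K+1$. Suppose that $N_k(0)<\infty$ and that $Z^I\psi$, $|I|\leq k$, have the regularity required in Lemma \ref{L2}. Then
$$N_k(0)\leq C_k(|f|_{k+r}+|w|_{k+r}|f|_r).$$
\end{Proposition}

{\bf Proof} The operator $z\triangle_{2n}$ commutes with $Z^I$, so $[Z^I,\hat L]=[Z^I,\mathcal R]$. We claim that for $|I|\leq k$
\begin{equation}\label{comm}
\|[Z^I,\mathcal R]\psi\|\leq C_ke^\tau\sum_{l=0}^k(1+|w|_{l+r})\EE_{k-l}.
\end{equation}
The second and fourth terms of (\ref{form2}) contribute multiples of $\theta\pt Z^{I'}\psi$ and $Z^{I'}\psi$ with $|I'|\leq k$. The third contributes multiples of $\varpi\theta E_iZ^{I'}\psi$ and $\varpi^2Z^{I'}\psi$. For the first we use
$$[Z^I,A\DD_0^2]=[Z^I,A]\DD_0^2+A[Z^I,\DD_0]\DD_0+A\DD_0[Z^I,\DD_0]$$
and move one factor $\DD_0$ to the left. This leaves multiples of $\DD_0Z^{I'}\psi$ and $Z^{I'}\psi$ with $|I'|\leq k$. All of these are bounded by $\EE_{|I'|}$. In every term, either $\varpi$ is a factor or a coefficient with planar value depending only on $\theta$ has been differentiated. This yields the factor $e^\tau$ and proves (\ref{comm}).

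Lemma \ref{L2} now gives
$$N_k(\tau)\leq C_k\Big(|f|_k+\sum_{l=1}^k(1+|w|_{l+r})N_{k-l}(0)+\int_{-\infty}^\tau e^{\tau'}N_k(\tau')d\tau'\Big).$$
We conclude by Gronwall's lemma, induction and (\ref{multi}). Note that the condition on $j$ does not depend on $k$.\fin

\subsection{Normal derivatives}

\begin{Proposition}\label{P6}
In the norms of $e^{j\tau}\CC^1$ we have
$$|\psi|_k\leq C_k\big(N_{k+r}(0)+|f|_{k+r}+|w|_{k+r}(N_r(0)+|f|_r)\big).$$
The derivatives on the left exist as soon as the right-hand side is finite.
\end{Proposition}

{\bf Proof} We omit the factor $e^{j\tau}$. By Sobolev's inequality on $Y$, at the cost of $d$ derivatives, $Z^I\psi$ and $\theta^{1/2}Z^I\psi_\theta$ are bounded in $L^2(\theta^{n-1}d\theta)$ uniformly in $(\tau,y)$. Integration from $\Theta$ gives $Z^I\psi=O(\theta^{-n/2})$.

On $\theta\leq\theta_*/2$ the equation reads
$$\theta\psi_{\theta\theta}+n\psi_\theta=\theta\pt g_1+g_2,$$
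where $g_1$ and $g_2-f/z$ are tame combinations of $Z^I\psi$, $|I|\leq2$. We invert $\triangle_{2n}$ as in \cite[Proposition 3]{Makino}. The condition at $\theta=0$ gives
\begin{equation}\label{inv}
\psi_\theta(\theta)=g_1(\theta)+\int_0^1(g_2-ng_1)(\vartheta\theta)\,\vartheta^{n-1}d\vartheta .
\end{equation}
Suppose that the $Z^I\psi$ are $O(\theta^{-\beta})$ with $0\leq\beta<n$. By (\ref{inv}) the same holds for the $Z^I\psi_\theta$, at the cost of two derivatives. So $\beta$ can be replaced by $\max(\beta-\frac12,0)$. After at most $n+1$ steps, $Z^I\psi$ is bounded.

Differentiation of (\ref{inv}) then bounds $Z^I\pt^{i+1}\psi$ by derivatives with at most $i$ factors $\pt$ and at most $|I|+2$ factors $Z$. Since $\pt$ counts twice in our norms, the total order does not increase. Induction on $i$ and (\ref{multi}) give the estimate on $\theta\leq\theta_*/2$.

On $\theta\geq\theta_*/2$ the equation expresses $z\pt\psi_\theta$ as a tame combination of $f$, of $Z^I\psi_\theta$ with $|I|\leq1$, and of $Z^I\psi$ with $|I|\leq2$. By induction, $Z^I(z\pt)^i\psi_\theta$ is bounded in $L^2(d\theta)$, again without increase of the total order. From
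$$|z||\eta|^2\leq C\int(|\eta|^2+|z\eta_\theta|^2)d\theta$$
we get $\psi_\theta\in|z|^{-1/2}\mathcal A\subset\CC^{-1}$, since $\alpha\leq1/2$. As $\psi$ is continuous across $\Sigma$, it lies in $\CC^0$. Then (\ref{form3}) gives $\TT\psi_\theta=e_2f/e_3-\mathcal N\psi\in\CC^0$, and Lemma \ref{L3} gives $\psi_\theta\in\CC^0$. Each step, including the proof of Lemma \ref{L3}, has used only a fixed number of additional derivatives.\fin

\subsection{Proof of Lemma \ref{L4}}

First let $j\geq K+1$ and $f\in e^{j\tau}\CC^0$. Multiply $f$ by a translate of a fixed cut-off function, so that it vanishes for $\tau\leq-k$. Appendix B gives a solution of (\ref{BP}) for this right-hand side with $N_{k-1}(0)<\infty$. By Proposition \ref{P6} it is regular enough for Proposition \ref{P5}, up to an order which tends to infinity with $k$. The two propositions bound each of its norms independently of $k$. By the Ascoli-Arzel\`a theorem we obtain a solution $\psi\in e^{j\tau}\CC^1$ of (\ref{BP}) controlled by $f$. For $\hat L_0$ this holds for every $j\geq1$, because then $K=0$.

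Now let $f\in e^\tau\CC^0$, and fix an integer $J\geq K+1$. We improve the decay by the model operator, as is customary for Fuchsian problems. The difference $\hat L-\hat L_0$ contains no $\pt^2$, and its coefficients are tame in $e^\tau\CC^0$. So it maps $e^{j\tau}\CC^1$ into $e^{(j+1)\tau}\CC^0$. Starting with $f_1=f/e_2$, we solve
$$\hat L_0\psi_j=f_j,\quad f_{j+1}=-(\hat L-\hat L_0)\psi_j\quad(1\leq j<J),\qquad\hat L\psi_J=f_J .$$
Then $\psi=\psi_1+\dots+\psi_J$ satisfies $\hat L\psi=f_1$. Since $J$ is fixed, $\psi$ is controlled by $f$.\fin

\section{Proof of the uniqueness}

We use the relative energy of Dafermos and DiPerna \cite{Dafermos}, \cite{DiPerna}. Here $\nabla u$ is of size $1/t$, so the constants matter.

Let $(\tilde h,\tilde u)$ be bounded and Lipschitz on $[0,T]\times\mathbb{R}^d$, with $\tilde h_+$ compactly supported. Put $\tilde\rho=\tilde h_+^n$, $\tilde P=P(\tilde\rho)$, $P^*=P(\rho^*)$, and
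$$W=u^*-\tilde u,\qquad U=nP^*-\tilde h\rho^*+\tilde P,$$
$$\mathcal J(t)=\int\Big(\frac12\rho^*|W|^2+U\Big)+\mathcal H_0-\mathcal H(t).$$
By Young's inequality $U\geq0$, with equality only if $\rho^*=\tilde\rho$. Test the momentum equation with $\tilde u$ and the mass equation with $\frac12|\tilde u|^2-\tilde h-V$. This is allowed, since all densities and fluxes are integrable. We find that $\mathcal J$ is absolutely continuous, after a change on a null set, and
\begin{equation}\label{rel}
\frac{d\mathcal J}{dt}=-\int\Big(\rho^*W\cdot(W\cdot\nabla)\tilde u+\rho^*W\cdot\mathbf e+(P^*-\tilde P)\dv\tilde u+(\rho^*-\tilde\rho)\tilde D\tilde h\Big).
\end{equation}
In this section $\tilde D$ is the material derivative of $\tilde u$, and $\mathbf e=\tilde D\tilde u+\nabla\tilde h+\nabla V$.

\medskip
{\it Step 1: extension into the vacuum.} Let $x=x_b(t,y)$ be the boundary, and put $v=u-u^b$. For $x<x_b$ define
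$$v=\chi(x)\,v(t,x_b,y),\qquad h=\max\{h_x(t,x_b,y)(x-x_b),\,-Mt^{2\delta-2}\}.$$
Here Cartesian components of $v$ are used, $\chi$ is a fixed cut-off equal to $1$ near $0$, and $M$ is a large constant. Beyond the collar, $v=0$ and $h=-Mt^{2\delta-2}$. After choosing $M$, we decrease $T$ so that $|h|\leq1$ in the vacuum and $\chi=1$ where the first alternative holds. With $\ell$ comparable to $t+x_+^{1/\delta}$, we have near the boundary and in the vacuum
\begin{equation}\label{size}
|h|+|v|^2+\ell|\partial_th|\leq C\ell^{2\delta-2},\quad|\partial_tv|+|\nabla h|\leq C\ell^{\delta-2},\quad|\nabla v|\leq C/\ell .
\end{equation}

For small $t_0>0$ we take
$$\tilde u=u^b+\chi_1v,\qquad\tilde h=\chi_1h-(1-\chi_1)t_0^{2\delta-2}.$$
Here $\chi_1\in[0,1]$ is a fixed smooth function of $t/t_0+x_+/t_0^\delta$, equal to $0$ below $1/2$ and to $1$ above $1$. It is $1$ deep inside the gas, and $x_+=0$ in the whole vacuum. For $t\geq t_0$ we have $(\tilde h,\tilde u)=(h,u)$.

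\medskip
{\it Step 2: $t\geq t_0$.} In the gas, $\mathbf e=0$ and the last two terms of (\ref{rel}) add up to $\frac1nU\dv u$. The matrix $\ell\nabla u$ differs by $O(\ell)$ from its planar value, which is $\ell\bar u_x$ times a projection of rank one. By Proposition \ref{P2}, both $\dv u$ and the symmetric part of $\nabla u$ are bounded below by $-n/(mt)-C$.

In the vacuum, $|\nabla u|\leq C$ and $U=nP^*+|h|\rho^*$. Consider first the set where $h$ is linear in $x$. Both $\mathbf e$ and $\tilde D(x-x_b)$ vanish at $x=x_b$, because $\tilde D$ is tangent to the boundary and $h$ is $C^1$ across it. Their $x$-derivatives are $O(t^{\delta-2})$ and $O(1)$ respectively. So on this set
$$|\mathbf e|\leq C|h|,\qquad\tilde Dh=\Big(\frac{\delta-2}{t}+O(1)\Big)h .$$
In the rest of the vacuum,
$$|\mathbf e|\leq C_1t^{\delta-2}=\frac{C_1|h|^{1/2}}{M^{1/2}t},\qquad\tilde Dh=\frac{2}{mt}h,$$
with $C_1$ independent of $M$. We choose $M=(mC_1)^2$. Since $\delta-2<2/m$, these bounds and (\ref{rel}) give
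\begin{equation}\label{late}
\frac{d\mathcal J}{dt}\leq\Big(\frac{2n+3}{mt}+C\Big)\mathcal J\qquad(t\geq t_0).
\end{equation}

{\it Step 3: $t\leq t_0$.} Put $\eta=t_0^{2\delta-2}$. Where $x\geq t_0^\delta$, and deeper inside, $(\tilde h,\tilde u)$ is the exact solution and $|\nabla\tilde u|\leq C/t_0$. Elsewhere, $\ell$ is comparable to $t_0$ on the support of $\chi_1$. By (\ref{size}) the integrand of (\ref{rel}) is there bounded by
$$Ct_0^{-1}\big(\rho^*|W|^2+P^*+\eta\rho^*+\tilde P+\eta\tilde\rho\big).$$
On a layer $|x|\leq Ct_0^\delta$ we have $|\tilde h|\leq C\eta$, and Young's inequality bounds the last four terms by $C(U+\eta^{n+1})$. On the vacuum side of this layer, $-\tilde h\geq\eta/C$, and they are bounded by $CU$. Therefore
$$\frac{d\mathcal J}{dt}\leq\frac C{t_0}\big(\mathcal J+t_0^\delta\eta^{n+1}\big).$$
Also $\mathcal J(0)\leq Ct_0^\delta\eta^{n+1}$, since $h_0\leq C\eta$ on the layer. Hence
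$$\mathcal J(t_0)\leq Ct_0^\delta\eta^{n+1}=Ct_0^{1+(2n+3)/m}.$$

By (\ref{late}), $\mathcal J(t)\leq Ct_0\,t^{(2n+3)/m}$ for $t\geq t_0$. For such $t$, $\mathcal J(t)$ does not depend on $t_0$. Letting $t_0\to0$ we get $\mathcal J=0$, which proves Theorem \ref{T2}.\fin

\bigskip
\noindent{\bf\Large Appendix}\medskip

\noindent{\bf A. Calculus in the spaces $\CC^l$}\medskip

On each side of $\Sigma$, use the variables $(\tau,\log|z|,y)$. Then $\mathcal A$ is the space of functions with bounded derivatives on the product of a quadrant and $Y$. Extend them across the edges of the quadrant by Seeley's operator \cite{Seeley}, and localize on $Y$. Convolve with a product of Schwartz kernels whose Fourier transforms have compact support and equal $1$ near $0$, at the scale $R^{-1}$ in $(\tau,y)$ and $R^{-2}$ in $\log|z|$.

For even $l\leq k$ this gives (\ref{smooth}) on $\mathcal A$ with $r=0$. The associated dyadic decomposition and Bernstein's inequality give
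$$|f|_i\leq C|f|_l^{\frac{k-i}{k-l}}|f|_k^{\frac{i-l}{k-l}}\qquad(l<i<k,\quad l,k\mbox{ even}).$$
This implies (\ref{multi}) and the usual Moser inequalities for products and compositions in $\mathcal A$. The same holds in $\mathcal S$.

In $e^{j\tau}\CC^l$ we smooth and interpolate each component of $e^{-j\tau}f$. To obtain $S_R$ on $\mathfrak E$, subtract from the smoothed $\Phi$ its Taylor polynomial of degree one at $\theta=\Theta$, times a cut-off. This costs two derivatives, and odd indices cost at most two more. So (\ref{smooth}) holds for $r\geq4$.

Let $l\geq0$. It is immediate from the definition that $\CC^l\subset\CC^{l-1}$, $\pt\CC^l\subset\CC^{l-1}$, and
$$z\CC^{l-1}=\{f\in\CC^l\ |\ f|_\Sigma=0\}.$$
Integration from $\Sigma$ maps $\CC^{l-1}$ into $\CC^l$, since
$$\int_0^z|z'|^\beta f_*(z')dz'=z|z|^\beta\int_0^1\vartheta^\beta f_*(\vartheta z)d\vartheta\qquad(\beta>-1).$$
If $f=\pi+|z|^{l+\alpha}f_*$ is vector valued, with polynomial part $\pi$, and $G$ is smooth, then
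$$G(f)=G(\pi)+|z|^{l+\alpha}\int_0^1G'(\pi+\vartheta|z|^{l+\alpha}f_*)f_*\,d\vartheta .$$
Expanding $G(\pi)$ in $z$, we see that the components of $G(f)$ are obtained from those of $f$ by products, compositions and averages in $\mathcal A$. So $\CC^l$ is an algebra, it is stable under smooth functions, and the Moser inequalities hold in it. Each of the operations above loses at most two derivatives. So does division by $\theta$ of a function vanishing at $\theta=0$.

\bigskip
\noindent{\bf B. Existence of solutions of the linear wave equation}\medskip

Let $f\in\CC^0$ vanish for large $-\tau$, and let $j,k$ be given. We construct a solution of (\ref{BP}) with $N_{k-1}(0)<\infty$. Here constants may depend on $w$ and $k$, but not on the large parameter $K'>j$.

Let $\mathfrak Y=L^2(e^{-2K'\tau}\theta^{n-1}d\tau d\theta dy)$. Let $\mathfrak X$ be the Hilbert space of those $\psi$ for which $\psi,\DD\psi,\theta^{1/2}E_i\psi\in\mathfrak Y$ and $\psi|_{\theta=\Theta}=0$. Let $\mathcal H^s$ be the Sobolev space of order $s$ on $(-\infty,0)\times Y$ with the weight $e^{-2K'\tau}$. For integers $s\geq0$ we norm it by the weighted $L^2$ norms of the derivatives $Z^I$, $|I|\leq s$. If $\psi\in\mathfrak X$ and $\hat L\psi\in\mathfrak Y$ off $\Sigma$, the traces in (\ref{BP}) exist in $\mathcal H^{-2}$, because $(\theta^n\psi_\theta)_\theta=\theta^{n-1}z^{-1}(\hat L-\mathcal R)\psi$.

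\medskip
{\bf Weak solutions.} Let $\phi$ be smooth with compact support in $\tau<0$, with no condition at $\theta=0,\Theta$. Apply the operator in braces in (\ref{form1}) to $\psi$ and pair it with $\phi$ in $\mathfrak Y$. Integrate its two second order terms by parts once, and drop the boundary terms. This defines a form $\mathfrak a(\psi,\phi)$, continuous in $\psi\in\mathfrak X$.

Given $\phi$, solve $\DD\psi=\phi$ with $\psi=0$ on $\theta=\Theta$ and for large $-\tau$. The field $\DD$ is $C^1$, tangent to $\theta=0$, and points inward on $\theta=\Theta$. So $\psi$ is $C^1$, and $\DD E_i\psi=E_i\phi+[\DD,E_i]\psi$ is continuous. Up to terms $O(\|\psi\|_{\mathfrak X}^2)$, $\mathfrak a(\psi,\phi)$ is the weighted integral of
$$2K'\phi^2+\tfrac12\DD\big(\theta G^{il}E_i\psi E_l\psi-\phi^2\big).$$
Integrate the second term by parts. The bulk term becomes $K'(\phi^2+\theta G^{il}E_i\psi E_l\psi)$. The boundary term on $\tau=0$ is non-negative, since $\phi=0$ there. The one on $\theta=\Theta$ is a positive multiple of $\beta^0(G^{00}-\theta(\beta^0)^2)\psi_\theta^2\geq0$. Also $\|\psi\|_{\mathfrak Y}\leq C\|\phi\|_{\mathfrak Y}$. So for large $K'$
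$$\mathfrak a(\psi,\phi)\geq\frac{K'}{C}\|\psi\|_{\mathfrak X}^2\geq\frac{K'}{C}\|\psi\|_{\mathfrak X}\|\phi\|_{\mathfrak Y}.$$

Thus the functional $\mathfrak a(\cdot,\phi)$ has norm at least $K'\|\phi\|_{\mathfrak Y}/C$. By Riesz' theorem there is a linear map $\mathfrak G:\mathfrak Y\to\mathfrak X$, of norm at most $C/K'$, such that
$$\mathfrak a(\mathfrak Gf',\phi)=-(e_2f'/e_1,\phi)_{\mathfrak Y}\qquad\mbox{for all }f'\in\mathfrak Y\mbox{ and all }\phi .$$
Then $\psi=\mathfrak Gf'$ satisfies $\hat L\psi=f'$. The natural boundary conditions say that $\theta^n(G^{0l}E_l\psi-\beta^0\DD\psi)$ vanishes at both ends. We have $\psi=0$ on $\theta=\Theta$ and $\psi=O(\theta^{-n/2})$ in $\mathcal H^0$. So these conditions reduce to those of (\ref{BP}).

\medskip
{\bf Regularity.} We use Kato's device of conjugating by an isomorphism \cite{Kato}. Put $\Lambda=\partial_\tau+(1-\Delta_Y)^{1/2}$. By the Fourier transformation in $\tau$, $\Lambda:\mathcal H^{s+1}\to\mathcal H^s$ is an isomorphism, whose inverse integrates from $\tau=-\infty$. Moreover $\Lambda^{-k}:\mathcal H^0\to\mathcal H^k$ is bounded uniformly in $K'$.

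Let $X$ be a first order operator in $(\tau,y)$ whose coefficients have bounded derivatives. By the pseudodifferential calculus on $Y$, the commutator $[\Lambda^k,X]$ maps $\mathcal H^k$ to $\mathcal H^0$, uniformly in $K'$. So does its commutator with another such operator. Hence, if $\Lambda^k\psi\in\mathfrak X$, the derivatives $Z^I$, $|I|\leq k$, of $\psi$, $\DD_0\psi$ and $\theta^{1/2}E_i\psi$ are bounded in $\mathfrak Y$ by $C\|\Lambda^k\psi\|_{\mathfrak X}$. The computation which gave (\ref{comm}), with $\Lambda^k$ in place of $Z^I$, then shows that
$$\mathfrak B=[\Lambda^k,\mathcal R]\Lambda^{-k}:\mathfrak X\to\mathfrak Y$$
is bounded uniformly in $K'$.

For large $K'$ the equation $\psi'=\mathfrak G(\Lambda^kf-\mathfrak B\psi')$ is therefore solved by a Neumann series. Since $\Lambda^k\hat L\Lambda^{-k}=\hat L+\mathfrak B$, and $\Lambda^{-k}$ preserves the boundary conditions, $\psi=\Lambda^{-k}\psi'$ solves (\ref{BP}). It satisfies $Z^I\psi\in\mathfrak X$ for $|I|\leq k$. Sobolev's inequality in $\tau$ gives $\EE_{k-1}=O(e^{K'\tau})$, and so $N_{k-1}(0)<\infty$.

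\end{document}
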